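\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Q}[Thm]{Question}
\theoremstyle{definition}
\newtheorem{Ex}[Thm]{Example}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\bar}{\overline}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\dee}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cU}{\mathcal U}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Vol}{Vol}
\numberwithin{equation}{section}

\begin{document}
\title{A Bernstein theorem for Fefferman's measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

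\begin{abstract}
We prove the analogue in $\C^2$ of Chern's affine Bernstein conjecture. If a smooth strongly pseudoconvex hypersurface bounds a convex domain and is stationary for Fefferman's measure, then in suitable complex affine coordinates it is a quadric $\Im w=|z|^2+\beta\Re z^2$. No growth or curvature condition is imposed, and the Webster metric is not assumed to be complete.

Convexity cannot be omitted: we exhibit a properly embedded stationary hypersurface with complete Webster metric and nowhere vanishing torsion.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Fefferman's measure}
Denote points of $\C^2$ by $x=(z,w)=(z,u+iv)$. Suppose that $Z\subset\C^2$ is a $C^\infty$ strongly pseudoconvex hypersurface, and choose a defining function $\rho$ that is negative on the pseudoconvex side. Put
\[
M(\rho)=\rho_{z\bar z}|\rho_w|^2+\rho_{w\bar w}|\rho_z|^2-2\Re(\rho_{z\bar w}\rho_{\bar z}\rho_w),
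\qquad
\sigma=2^{4/3}M(\rho)^{1/3}\,\frac{dS}{|d\rho|},
\]
where $dS$ is euclidean surface measure. The measure $\sigma$, introduced by Fefferman [Fef], is independent of $\rho$. A biholomorphic map $\Phi$ multiplies it by $|\det\Phi'|^{4/3}$.

We call $Z$ \emph{stationary} if the first variation of $\int_Z\sigma$ vanishes for all compactly supported perturbations. This condition is preserved by biholomorphic maps with constant Jacobian, and in particular by complex affine maps. It was studied by Hammond [Ham] and by Barrett and Hammond [BH, \S3], and later by Donaldson and Lehmann [DL]. For a graph $v=F(z,u)$ it is a nonlinear equation of fourth order, written $\mathcal L_1(F)=0$ in [BH]. The basic solution is the Heisenberg hypersurface $v=|z|^2$.

\subsection{The Bernstein problem}
Our main result determines all global convex solutions.

\begin{Thm}\label{T:main}
Let $\Omega\subsetneq\C^2$ be a convex domain with smooth strongly pseudoconvex boundary $Z$. Then $Z$ is stationary if and only if a complex affine map carries $\Omega$ onto
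\[
\{v>|z|^2+\beta\Re z^2\}\quad\text{for some }\beta\in[0,1].
\]
\end{Thm}

\begin{Cor}\label{C:main}
A smooth convex function $F$ on $\C\times\R$ whose graph is strongly pseudoconvex and which satisfies $\mathcal L_1(F)=0$ is a quadratic polynomial.
\end{Cor}

\subsection{Plan of paper}
Earlier work and the strategy of the proof are described in \S\ref{S:affine}. Local formulas and examples occupy \S\ref{S:local}. In \S\ref{S:est} we prove estimates that hold uniformly for all convex solutions, and in \S\ref{S:cone} we study the asymptotic cone of a solution. The classification is carried out in \S\ref{S:proof}.

\section{Comparison with equiaffine geometry}\label{S:affine}

On tubes over convex real hypersurfaces, Fefferman's measure reduces to Blaschke's affine surface area [BH, \S2]. Chern [Che] asked whether an entire locally strongly convex graph in $\R^3$ that is stationary for affine area must be a paraboloid. Calabi [Cal] proved this assuming also that the affine metric is complete, and Trudinger and Wang [TW] removed that assumption. The recent preprints [OA1] and [OA2] extend the result to graphs of dimension at most nine and give a smooth counterexample in dimension ten. Theorem \ref{T:main} is the counterpart in $\C^2$ of the Trudinger--Wang theorem.

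Two special cases are elementary. A stationary tube in $\C^2$ lies over a parabola, and entire graphs $v=F(z)$ are handled by Liouville's theorem (see Example \ref{X:rigid}). For the related isoperimetric problem, the compact critical hypersurfaces are classified in [BH, \S4.1] by means of a theorem of Li [Li]. We know of no earlier classification of non-compact stationary hypersurfaces without a symmetry assumption.

From the real theory we take the general scheme of studying limits of affine images [TW]. Lemma \ref{L:L1} is a plurisubharmonic version of the estimates on caps used in that theory; compare the cap identity of [OA1], which also varies a hypersurface by a cutoff multiple of its support function. Rescaling of convex domains by complex affine maps goes back to Frankel [Fra], and the role of complex discs in the limits has been developed by Zimmer [Zim].

The real proofs finish with elliptic regularity, which is not available here. We use instead the fact that the Webster torsion of a stationary hypersurface is a CR function. It can therefore be paired with holomorphic vector fields, much as the Cartan tensor of an obstruction flat hypersurface is in the work of Curry and Ebenfelt [CE]. With an ordinary cutoff at distance $r$, the resulting identity has an error of size $r^{1/3}$. A holomorphic weight of size $r^{-1/2}$ creates no further error, and a separation argument shows that it can be chosen without destroying positivity. Thus the torsion vanishes. A concavity property of the Kobayashi metric then singles out the quadrics.

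\section{Stationary hypersurfaces}\label{S:local}

\subsection{First variation}
Let $(\cdot,\cdot)$ be the hermitian product on $\C^2$, let $\ip\cdot\cdot$ be its real part, and let $J$ be multiplication by $i$. Primes denote euclidean derivatives, while $\nabla$ and $\dv$ refer to the induced metric on $Z$. Let $\nu$ be the outward unit normal, $h$ the second fundamental form, $H$ the complex tangent line and $h_H$ the restriction of $h$ to $H$. Set $\tau=J\nu$ and
\[
\lambda=\tr_Hh>0,\qquad W=\lambda^{-2/3},\qquad a=h(\tau,\tau).
\]
Define $b\in H$ by $\ip bX=h(\tau,X)$ for $X\in H$. Then $\sigma=\lambda^{1/3}dS$. If $Z$ is convex then $h\ge0$, so
\begin{equation}\label{E:convex}
|h_H|\le\lambda,\qquad |b|^2\le a\lambda,\qquad W|b|\le W^{1/4}a^{1/2}.
\end{equation}

\begin{Lem}\label{L:var}
Let $Z$ be convex. Under the variation $x\mapsto x+tY(x)$, the derivative of $\sigma$ at $t=0$ is
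\[
\dot\sigma=W\Bigl(-\tfrac13\ip{\tr_HY''}{\nu}+O\bigl((\lambda+|b|)|Y'|\bigr)\Bigr)dS,
\]
with an absolute implied constant. Wherever $Y$ is holomorphic, $\dot\sigma=\frac43\Re(\tr_\C Y')\,\sigma$.
\end{Lem}

\begin{proof}
The second fundamental form, pulled back to $Z$, has derivative $\ip{Y'\nu}\nu h-\ip{Y''}\nu$. The area element has logarithmic derivative $O(|Y'|)$. An orthonormal basis of the moving complex tangent line can be chosen so that its pullback has derivative $O(|Y'|)$. Since $|h(X,\cdot)|\le\lambda+|b|$ for unit $X\in H$, the first formula follows. The second is the infinitesimal form of the transformation law.
\end{proof}

For functions on $Z$ put $\Lambda=\tr_H\nabla^2$. Thus $\Lambda f\le0$ at a local maximum of $f$, and a function $\psi$ defined near $Z$ satisfies
\begin{equation}\label{E:ambient}
\Lambda\psi=\tr_H\psi''-\lambda\,\dee_\nu\psi.
\end{equation}

\begin{Lem}\label{L:sub}
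If $Z$ is convex and stationary then $\Lambda(W^3)\ge0$.
\end{Lem}

\begin{proof}
Under a normal variation with speed $\phi$, the shape operator has derivative $-\nabla^2\phi-\phi h^2$, and $\dot\nu=-\nabla\phi$. Differentiating $\lambda=\tr h-h(J\nu,J\nu)$ gives
\[
\dot\lambda=-\Lambda\phi-2\ip{Jb}{\nabla\phi}-(|h_H|^2+|b|^2)\phi .
\]
Stationarity says that $\int W\bigl(\dot\lambda+3\lambda(\lambda+a)\phi\bigr)dS=0$.

We have $\nabla_X\tau=J(hX)^H$, where the superscript denotes projection to $H$. Hence $\dv\tau=0$, $\nabla_\tau\tau=Jb$ and $\Lambda\phi=\dv\nabla^H\phi+\ip{Jb}{\nabla\phi}$. The Ricci identity and the Gauss equation give
\[
\dv(Jb)=\operatorname{Ric}(\tau,\tau)+\tr\bigl((Jh_H)^2\bigr)=a\lambda-|b|^2+|h_H|^2-\lambda^2.
\]
Integrating by parts, we obtain the Euler equation in the form
\[
\Lambda W=4\ip{Jb}{\nabla W}+\bigl(6a\lambda-4|b|^2+2|h_H|^2\bigr)W.
\]
By \eqref{E:convex} the right side is at least $-4|b||\nabla^HW|+2|b|^2W\ge-2|\nabla^HW|^2/W$. This is equivalent to the assertion.
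\end{proof}

\subsection{Curvature and torsion}
From now on we rescale $\rho$ so that $M(\rho)=1$ on $Z$. Put
\[
L=\rho_w\dee_z-\rho_z\dee_w,\qquad T=[\bar L,L],\qquad U=Lx=(\rho_w,-\rho_z).
\]
Then $\bar Lx=0$ and $Tx=\bar LU$. Moreover
\begin{equation}\label{E:frame}
\det(\bar LU,U)=1,\qquad |U|^2=2^{2/3}W,\qquad \dee\rho(X)\,\sigma=2^{1/3}(X,\nu)\,dS\quad(X\in\C^2).
\end{equation}
Applying $\bar L$ to the first equation shows that
\begin{equation}\label{E:g}
\bar L^2U=\bar gU
\end{equation}
for some function $g$. Since $[T,\bar L]x=-\bar gU$, there is a function $k$ with
\begin{equation}\label{E:brackets}
[T,\bar L]=-\bar gL+k\bar L,\qquad [T,L]=g\bar L-\bar kL.
\end{equation}
The Jacobi identity says that $k$ is real and that $\bar Lg=Lk$. (The latter is the pseudo-Einstein condition of [CY].) Applying the second bracket to $x$ gives
\begin{equation}\label{E:k}
kU=2L\bar LU-\bar LLU.
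\end{equation}

The relations \eqref{E:brackets} are dual to Webster's structure equations for the contact form $i\dee\rho$. Up to nonzero constant factors, $k$ is the Webster curvature and $g$ is the torsion, so $k$ and $|g|$ are constant multiples of the invariants $\kappa$ and $\gamma$ of [BH]. We shall use Hammond's theorem that \emph{$Z$ is stationary if and only if $k\equiv0$} ([Ham]; see [BH, \S\S3.2, 6.2] or [DL, \S2]). In that case $\bar Lg=0$.

The frame $U,\,iU,\,i\bar LU$ of $Z$ has euclidean volume $|U|$, so its $\sigma$-volume is constant. By \eqref{E:brackets}, $L$ and $\bar L$ are therefore divergence free with respect to $\sigma$.

Under a complex linear map $A$, with $\Delta=|\det A|$, these objects transform by
\begin{equation}\label{E:scale}
\rho\mapsto\Delta^{2/3}\rho,\qquad U\mapsto\frac{\Delta^{2/3}}{\det A}\,AU,\qquad |g|^2\sigma\mapsto|g|^2\sigma .
\end{equation}

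\begin{Lem}\label{L:identity}
Let $Z$ be convex and stationary, let $X$ be a holomorphic $\C^2$-valued function near $Z$, and let $\chi$ be a smooth function whose support meets $Z$ in a compact set. Then, with an absolute constant $C$,
\[
\Bigl|\int_Z\chi|g|^2(X,\nu)\,dS\Bigr|\le C\int_Z|X||g|\,W\bigl(|\chi''|+(\lambda+|b|)|\chi'|\bigr)dS .
\]
\end{Lem}

\begin{proof}
By \eqref{E:frame} it suffices to estimate $\int\chi f|g|^2q\,\sigma$, where $f$ is a component of $X$ and $q$ is a component of $U$. Write $L=|U|E$ and $q=|U|n$. Up to sign, $n$ and the coefficients of $E$ are components of $\bar\nu$. We have
\[
\bar L\chi\,\bar Lq=\tfrac12n\,\bar E\chi\,\bar L|U|^2+|U|^2\,\bar E\chi\,\bar Ln .
\]
Now use \eqref{E:g}, the equation $\bar L(fg)=0$ and two integrations by parts:
\[
\int\chi f|g|^2q\,\sigma=-\int fg\,\bar L\chi\,\bar Lq\,\sigma
=\int fg\Bigl(\tfrac12\bar E(n\bar E\chi)-\bar En\,\bar E\chi\Bigr)|U|^3\sigma .
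\]
Finally, $|U|^3\sigma=2W\,dS$, and derivatives of $\nu$ along unit vectors in $H$ are bounded by $\lambda+|b|$.
\end{proof}

\subsection{Examples}

\begin{Ex}\label{X:rigid}
For a hypersurface $v=F(z)$, the function $|\rho_w|^2$ is a constant multiple of $F_{z\bar z}^{-2/3}$. By \eqref{E:k}, the hypersurface is stationary exactly when this function is harmonic, as observed in [BH, \S3.3]. In particular the quadrics in Theorem \ref{T:main} are stationary.
\end{Ex}

\begin{Ex}
The hypersurface $v=|z+\eps e^{iw}|^2$ is a volume-preserving image of the Heisenberg hypersurface. For small $\eps>0$ it is a smooth graph over all of $\C\times\R$, because at each zero of $v-|z+\eps e^{iw}|^2$ the $v$-derivative is at least $1-2\eps\sqrt v\,e^{-v}>0$. So Corollary \ref{C:main} fails without convexity.
\end{Ex}

\begin{Ex}\label{X:cat}
Put $y=\Im z$ and $\zeta=yw-1$. For $0<c<1$ consider the properly embedded hypersurface
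\[
Z_c=\{y>0,\ |\zeta|=c\}.
\]
On $Z_c$ we have $M(|\zeta|^2-c^2)=\frac12c^2(1-c^2)$. Thus $Z_c$ is strongly pseudoconvex, and this defining function is normalized up to a constant factor. Ignoring a constant factor in $L$, we find
\[
Ly=y\bar\zeta,\qquad L\zeta=-\zeta(1+\bar\zeta),\qquad L\bar\zeta=\bar\zeta(1+\bar\zeta).
\]
The first component of $U$ is a constant multiple of $q=y\bar\zeta$, and
\[
\bar Lq=-q,\qquad Lq=(1+2\bar\zeta)q,\qquad 2L\bar Lq-\bar LLq=(2c^2-1)q .
\]
By \eqref{E:g} and \eqref{E:k}, the hypersurface $Z_{1/\sqrt2}$ is stationary and its torsion is a nonzero constant. No open piece of it is a constant-Jacobian image of a piece of the Heisenberg hypersurface. Since $|Lz|+|Tz|\le Cy$, the proper map $z$ is Lipschitz from the Webster metric to the hyperbolic metric on $\{y>0\}$. Hence the Webster metric is complete.
\end{Ex}

\section{Estimates for convex solutions}\label{S:est}

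\subsection{Normalized domains}
Call a convex domain \emph{proper} if it contains no complex affine line. Let $\cS$ be the class of convex domains $\Omega\subsetneq\C^2$ whose boundary $Z$ is smooth, strongly pseudoconvex and stationary. Its members are proper, since otherwise $Z$ would be a union of complex lines. We write $B_R$ for the euclidean ball of radius $R$ about $0$.

A convex domain $D$ is \emph{normalized} if
\[
\{|z|+|w|<1\}\subset D\subset\{\Re z<1,\ \Re w<1\}.
\]
Every proper $D$ can be normalized by a complex affine map taking a given $p\in D$ to $0$. To see this, take $p=0$. The complex linear forms $\ell$ with $\Re\ell\le1$ on $D$ make up a compact set spanning the dual space. Use as coordinates two of them whose determinant has maximal modulus. By Cramer's rule all the others have coefficients of modulus at most one, which gives the first inclusion.

For $p\in D$ put
\[
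I_p=\{\xi: p+\zeta\xi\in D\text{ for all }|\zeta|\le1\},
\]
and let $\|\cdot\|_p$ be the norm with unit ball $I_p$. For normalized $D$ we have $2^{-1/2}|\xi|\le\|\xi\|_0\le2^{1/2}|\xi|$.

Convergence of convex domains means local Hausdorff convergence of their closures. The normalized domains form a compact family. If $D_j\to D$ with $D$ proper, and $p\in D$, then the sets $I_p(D_j)$ eventually lie between two fixed balls. So the maps normalizing $D_j$ at $p$ are bounded, and so are their inverses. Local estimates for normalized members of $\cS$ therefore hold uniformly along any sequence in $\cS$ with a proper limit. We call such a limit a \emph{limit domain}. By a diagonal argument, a proper limit of complex affine images of a limit domain is again a limit domain.

\subsection{An integral bound}

\begin{Lem}\label{L:L1}
There are absolute constants $C,N$ such that for normalized $\Omega\in\cS$ and $R\ge1$,
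\[
\int_{Z\cap B_R}(1+\lambda+a+W+W|b|)\,dS\le CR^N .
\]
\end{Lem}

\begin{proof}
In this proof $C$ and $N$ may increase from line to line. By convexity $Z\cap B_R$ has area at most $CR^3$, and $\ip x\nu\ge2^{-1/2}$. The tangential part of $x$ has divergence $3-(\lambda+a)\ip x\nu$. Integrating against a cutoff function gives the bound for $\lambda+a$.

Put
\begin{equation}\label{E:cayley}
s_1=\frac1{2-z},\qquad s_2=\frac1{2-w},
\end{equation}
and $\psi_0=|s_1s_2|^2+|s_1^2s_2|^2+|s_1s_2^2|^2$. On $\bar\Omega$ we have
\[
C^{-1}(1+|x|)^{-4}\le\psi_0\le C(1+|x|)^{-2}.
\]
Since $2-z$ and $2-w$ are ratios of the three holomorphic functions used, the complex Hessian of $\psi_0$ is at least $C^{-1}(1+|x|)^{-N}$ there. With $\delta$ a small multiple of $R^{-4}$, set $\psi=\max(\psi_0-\delta,0)$. Then $\psi\ge\delta$ on $Z\cap B_R$, and $\psi=0$ on $Z\setminus B_{CR^2}$.

Apply Lemma \ref{L:var} with $Y=\psi^4x$. We have
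\[
\ip{\tr_HY''}\nu=\ip x\nu\tr_H(\psi^4)''\ge C^{-1}R^{-N}\psi^3,\qquad |Y'|\le CR^N\psi^3.
\]
Since $\int\dot\sigma=0$, it follows from \eqref{E:convex} and Young's inequality that
\begin{align*}
\int W\psi^3dS&\le CR^N\int\bigl(\lambda^{1/3}+W^{1/4}a^{1/2}\bigr)\psi^3dS\\
&\le\frac12\int W\psi^3dS+CR^N\int(1+\lambda+a)\psi^3dS .
\end{align*}
This bounds the integral of $W$. The remaining term is handled by \eqref{E:convex}.
\end{proof}

\subsection{Complex discs}
We will use the following consequence of the existence of supporting hyperplanes. A complex affine disc in $\bar D$ whose center is on the boundary $bD$ lies entirely in $bD$.

\begin{Prop}\label{P:disc}
The boundary of a limit domain contains no complex affine disc.
\end{Prop}

\begin{proof}
Suppose that $D$ is a counterexample. Choose coordinates in which the disc lies in $\{w=0\}$ with center $0$, and $D\subset\{v>0\}$. Let $G$ be the interior of $\{z:(z,0)\in\bar D\}$, and let $\Gamma$ be the open cone generated by $\{w:(0,w)\in D\}$. We claim that
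\[
\{(z,tw):(z,w)\in D\}\longrightarrow G\times\Gamma\qquad\text{as }t\to\infty.
\]
If $(z,w)\in D$, then a convex combination with $(-\eps z,0)$ shows that $w\in\Gamma$. So every limit point lies in $\bar G\times\bar\Gamma$. Conversely, let $(z,w)\in G\times\Gamma$ and fix $\delta>0$ with $z/(1-\delta)\in G$. Combining $(z/(1-\delta),0)$ with $(0,\eps w)$ shows that $(z,\delta\eps w)\in D$ for all small $\eps>0$. This proves the claim.

The product $G\times\Gamma$ is proper, so it is the limit of some $\Omega_j\in\cS$. Its boundary contains an open piece of a real hyperplane. Over a ball in this piece, the $Z_j$ are graphs of convex functions tending uniformly to zero. On a smaller ball their gradients also tend uniformly to zero. Let $Q_j\subset Z_j$ be the graph over the smaller ball. The divergence form of the mean curvature gives $\int_{Q_j}(\lambda+a)\,dS\to0$. By H\"older's inequality and Lemma \ref{L:L1},
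\[
\int_{Q_j}dS\le\Bigl(\int_{Q_j}\lambda\,dS\Bigr)^{2/5}\Bigl(\int_{Q_j}W\,dS\Bigr)^{3/5}\longrightarrow0,
\]
which is absurd.
\end{proof}

\subsection{A pointwise bound}
For $\Omega\in\cS$, $x\in Z$ and $p\in\Omega$ define
\[
\Theta(x,p)=\Vol(I_p)^{1/6}\,\|U(x)\|_p .
\]
By \eqref{E:scale} this is invariant under complex affine maps. If $\Omega$ is normalized, then $\Theta(x,0)$ is comparable to $W(x)^{1/2}$ with absolute constants.

\begin{Lem}\label{L:step}
Fix $R>0$. The following statements hold for all $\Omega\in\cS$, $p\in\Omega$ and $x\in Z$ with $\|x-p\|_p\le R$.
\begin{enumerate}
\item[(a)] There is $\delta=\delta(R)\in(0,1)$ such that $I_q\subset\frac12I_p$ whenever $q\in\Omega$ and $\|q-x\|_p\le\delta R$.
\item[(b)] For each $A>1$ there is $K=K(R,A)$ such that, if $\Theta(x,p)\ge K$, then some $y\in Z$ satisfies $\|y-x\|_p\le\frac12$ and $\Theta(y,p)\ge A\,\Theta(x,p)$.
\end{enumerate}
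\end{Lem}

\begin{proof}
If either statement fails, normalize a sequence of counterexamples at $p$. We may assume that $\Omega_j\to D$ and $x_j\to x_\infty\in bD$.

In case (a) we get discs in $\Omega_j$, with radii bounded below, whose centers tend to $x_\infty$. In the limit this contradicts Proposition \ref{P:disc}.

In case (b) we have $W_j(x_j)\to\infty$. Let $B$ be the closed ball of radius $\frac14$ about $x_\infty$. For large $j$, the functions $f_j=(W_j/W_j(x_j))^3$ are bounded on $Z_j\cap B$ by a fixed constant $A_0$. After a translation and a unitary map, $x_\infty=0$ and $D\subset\{v>0\}$. By Proposition \ref{P:disc} the convex set $\bar D\cap\{w=0\}$ lies in a real line, which we may take to be the real $z$-axis. Consider
\[
\psi=|x|^2-A_1\Re z^2+A_2\Re\Bigl(\frac1{1-iA_3w}-1\Bigr).
\]
We choose the positive constants so that
\begin{equation}\label{E:peak}
\psi<\tfrac14\ \text{ on }\bar D\cap B,\qquad \psi<-A_0\ \text{ on }\bar D\cap bB .
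\end{equation}
For large $A_1$, the sum of the first two terms satisfies these inequalities where $w=0$, hence by compactness where $|w|\le\eps$ for some $\eps>0$. The third term is nonpositive on $\bar D$. If $A_3=2/\eps$, it is at most $-A_2/2$ where $|w|\ge\eps$. So a large $A_2$ gives \eqref{E:peak}.

For large $j$, the function $\psi$ is smooth near $Z_j\cap B$, with uniformly bounded derivatives, and \eqref{E:peak} holds with $Z_j$ in place of $\bar D$. Since $(f_j+\psi)(x_j)\to1$, the maximum of $f_j+\psi$ on $Z_j\cap B$ is attained at an interior point $y_j$ with $f_j(y_j)\ge\frac12$. In particular $\lambda_j(y_j)\to0$. But at $y_j$, Lemma \ref{L:sub} and \eqref{E:ambient} give
\[
0\ge\Lambda(f_j+\psi)\ge4-\lambda_j\,\dee_\nu\psi\longrightarrow4,
\]
a contradiction.
\end{proof}

\begin{Prop}\label{P:bounds}
For each $R$ there is $C_R$ such that every normalized $\Omega\in\cS$ satisfies
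\[
\sup_{Z\cap B_R}W+\int_{Z\cap B_R}\bigl(|g|^2+W^2(1+\lambda+|b|)^2\bigr)dS\le C_R .
\]
\end{Prop}

\begin{proof}
Let $R>2$. Take $\delta$ from Lemma \ref{L:step}(a), and take $K$ from part (b) with $A=(2/\delta)^3$. To bound $W$, it suffices to show that $\Theta(x_0,0)<K$ whenever $x_0\in Z$ and $\|x_0\|_0\le R-2$. Suppose not. We construct points $x_j\in Z$ such that, with $p_j=(1-\delta^j)x_j$,
\begin{gather}
\|x_{j+1}-x_j\|_{p_j}\le\tfrac12,\qquad \tfrac\delta2I_{p_j}\subset I_{p_{j+1}}\subset\tfrac12I_{p_j},\label{E:it1}\\
\Theta(x_{j+1},p_{j+1})\ge(2/\delta)^2\,\Theta(x_j,p_j).\label{E:it2}
\end{gather}
Note that $p_0=0$, so \eqref{E:it1} gives $\|x_{j+1}-x_j\|_0\le2^{-j-1}$. Thus all the points constructed satisfy $\|x_j\|_0\le R-1$.

Suppose $x_j$ has been found. By convexity $I_{p_j}\supset\delta^jI_0$, so $\|x_j-p_j\|_{p_j}\le R-1$. Part (b) of the lemma supplies $x_{j+1}$ with $\|x_{j+1}-x_j\|_{p_j}\le\frac12$ and $\Theta(x_{j+1},p_j)\ge A\,\Theta(x_j,p_j)$. We have
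\[
\|x_{j+1}-p_j\|_{p_j}\le R,\qquad \|x_{j+1}-p_{j+1}\|_{p_j}\le\delta\|x_{j+1}\|_0\le\delta R,
\]
so part (a) gives $I_{p_{j+1}}\subset\frac12I_{p_j}$. The point $q=(1-\delta^j)x_{j+1}$ satisfies $\|q-p_j\|_{p_j}\le\frac12$, so $q+\frac12I_{p_j}\subset\Omega$. As $p_{j+1}=(1-\delta)x_{j+1}+\delta q$, the other inclusion in \eqref{E:it1} follows. The two inclusions imply $\Theta(\cdot,p_{j+1})\ge(\delta/2)^{2/3}\Theta(\cdot,p_j)$, which gives \eqref{E:it2}.

They also imply $\Theta(\cdot,p_j)\le(2/\delta)^j\Theta(\cdot,0)$. Hence $\Theta(x_j,0)\ge(2/\delta)^jK\to\infty$. This is impossible, because the $x_j$ converge to a point of $Z$, where $U$ is continuous.

So $W$ is bounded on each ball. Since $W^2\lambda^2=\lambda^{2/3}$ and $W^2|b|^2\le W^{1/2}a$, Lemma \ref{L:L1} bounds the integral of $W^2(1+\lambda+|b|)^2$. Finally, apply Lemma \ref{L:identity} with $X=x$ and $\chi=\eta^4$, where $\eta$ is a cutoff supported in $B_{2R}$ and equal to one on $B_R$. As $\Re(x,\nu)\ge2^{-1/2}$, we get
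\[
\int\eta^4|g|^2dS\le C_R\int\eta^2|g|\,W(1+\lambda+|b|)\,dS .
\]
The Cauchy--Schwarz inequality completes the proof.
\end{proof}

\section{The asymptotic cone}\label{S:cone}

Fix $\Omega\in\cS$ with $0\in\Omega$. Its asymptotic cone $\cC$ is the set of limits of $x_j/t_j$ with $x_j\in\Omega$ and $t_j\to\infty$. It is a closed convex cone containing no complex line, and $\Omega+\cC=\Omega$. We call $\cC$ \emph{pointed} if it contains no real line.

Write $S_\theta=\{se^{i\phi}:s\ge0,\ |\phi|\le\theta/2\}$. Let $\theta\in[0,\pi]$ be the largest number such that $S_\theta\,e\subset\cC$ for some vector $e\ne0$. If $\cC=\{0\}$ we put $\theta=0$.

\begin{Lem}\label{L:sep}
Assume that $\cC$ is pointed or that $\theta>0$. If $\theta<\theta'<\pi$, then $\ell(\cC)\subset S_{\theta'}$ for some complex linear form $\ell\neq0$. When $\cC$ is pointed, $\ell$ can be chosen without zeros on $\cC\setminus\{0\}$.
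\end{Lem}

\begin{proof}
The cones $\cC_\pm=e^{\pm i\theta'/2}\cC$ meet only at $0$, since a common nonzero vector $\xi$ would give $S_{\theta'}\xi\subset\cC$. If $\cC$ is pointed, then $\cC_+-\cC_-$ is closed and pointed, so some real linear form $\Im\ell$ is positive on its nonzero elements. If $\theta>0$, then $\cC$ is not a real subspace, so $\cC_\pm$ have disjoint relative interiors and can be separated. In both cases
\[
\Im(e^{i\theta'/2}\ell)\ge0\ge\Im(e^{-i\theta'/2}\ell)\quad\text{on }\cC,
\]
as required.
\end{proof}

For large $x\in\bar\Omega$, the direction $x/|x|$ is close to $\cC$. So if $\ell(\cC\setminus\{0\})\subset S_{\theta'}\setminus\{0\}$ and $\theta'<\theta''<\pi$, then for a sufficiently large constant $A>0$,
\begin{equation}\label{E:weight}
|\arg(\ell+A)|\le\theta''/2,\qquad |\ell+A|\ge c(1+|x|)\qquad\text{on }\bar\Omega.
\end{equation}

\begin{Prop}\label{P:sector}
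We have $\theta>0$.
\end{Prop}

\begin{proof}
Suppose that $\theta=0$. We may take $\Omega$ to be normalized.

First let $\cC$ be pointed. Fix an integer $m$ greater than the exponent $N$ of Lemma \ref{L:L1}. Choose $f=\ell+A$ as in \eqref{E:weight}, with $(m+1)\theta''<\pi$, and choose $\xi$ with $\ell(\xi)=1$. Apply Lemma \ref{L:var} to $Y=\chi(x/R)f^{-m}\xi$, where $\chi$ is supported in $B_2$ and equals one on $B_1$. On $Z\cap B_R$ we have
\[
\dot\sigma=-\tfrac43m\Re(f^{-m-1})\,\sigma<0 .
\]
By Lemma \ref{L:L1}, the rest of $Z$ contributes $O(R^{N-m})$ to $\int\dot\sigma$. For large $R$ this contradicts stationarity.

Now let $\cC$ contain a real line. After a linear change of coordinates this is the $u$-axis. Since $\theta=0$, that axis is all of $\cC\cap\{z=0\}$, and so $|v|\le C(1+|z|)$ on $\Omega$. Let $G$ be the projection of $\Omega$ to the $z$-plane. The lower part of $Z$ is a smooth graph $v=F(z)$ over $G$. By Example \ref{X:rigid}, $|\rho_w|^2$ defines a positive harmonic function on $G$. It tends to zero at each point of $bG$, because the tangent hyperplanes of $Z$ over $bG$ are parallel to the $w$-axis. Its extension by zero is thus subharmonic on $\C$. By \eqref{E:frame}, Lemma \ref{L:L1} and the mean value inequality, it has polynomial growth.

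By the Phragm\'en--Lindel\"of principle, $G$ lies neither in a strip nor in sectors of arbitrarily small opening. Hence the asymptotic cone of $G$ has interior points. It follows that $\cC$ contains vectors $\xi_1,\xi_2$ whose $z$-components are independent over $\R$. The real span of $\xi_1,\xi_2$ and the $u$-axis is three-dimensional, so it contains a complex line. This line is not the $w$-axis, so it projects isomorphically to the $z$-plane. It therefore meets $\R_+\xi_1+\R_+\xi_2+\R(0,1)\subset\cC$ in a sector of positive opening, a contradiction.
\end{proof}

Fix $e\ne0$ with $S_\theta\,e\subset\cC$. If $\theta<\pi$, then for every small $\eps>0$ there is a complex linear form $\ell_\eps$ with
\begin{equation}\label{E:ell}
\ell_\eps(e)=1,\qquad \ell_\eps(\cC)\subset S_{\theta+\eps},
\end{equation}
which has no zeros on $\cC\setminus\{0\}$ when $\cC$ is pointed.

To see this, take $\ell$ from Lemma \ref{L:sep} with $\theta'=\theta+\eps/2$. In the pointed case $\ell(e)\neq0$ by construction. If $\cC$ contains a real line $V$, then $\ker\ell=\C V$, and $e\in\C V$ would make $V+S_\theta e$ contain a half-plane. So again $\ell(e)\ne0$. Now $S_\theta\ell(e)\subset S_{\theta'}$ gives $|\arg\ell(e)|\le\eps/4$, and we may take $\ell_\eps=\ell/\ell(e)$.

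\section{The classification}\label{S:proof}

\subsection{Rescaling along the cone}\label{SS:rescale}
Choose linear coordinates with $e=(0,1)$ and $\Re w\ge0$ on $\cC$, as follows. If $\theta<\pi$, take $w=\ell_\eps$ with $\eps<\min(\theta/2,\pi-\theta)$. If $\theta=\pi$, take $w=\ell/\ell(e)$, where $\Re\ell$ is bounded above on $\Omega$ and $\ell(e)\ne0$.

For $t\ge0$, let $r(t)$ be the largest number such that $\{|z|<r(t)\}\times\{t\}\subset\Omega$. The function $r$ is positive, finite and concave. Hence it is nondecreasing, and $r(t)/t$ is nonincreasing. For $t\ge1$ put
\[
A_t(z,w)=\Bigl(\frac z{r(t)},\frac wt\Bigr),\qquad\Omega_t=A_t\Omega .
\]
Each $\Omega_t$ contains $\{0\}\times S_\theta$ and $\{|z|<1\}\times\{1\}$, and hence a fixed ball about $(0,1)$.

Let $D$ be the limit of $\Omega_t$ along a sequence $t\to\infty$. If $x_t\in\Omega$ and $A_tx_t$ converges, then $x_t/t$ is bounded and accumulates in $\cC$. Thus $D\subset\{\Re w>0\}$. A complex line in $D$ would have to be parallel to the $z$-axis. This is excluded because $bD$ contains a point with $|z|=1$, $w=1$. So $D$ is a limit domain, and the estimates of Proposition \ref{P:bounds} hold for $\Omega_t$ uniformly in $t\geq1$.

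We have $r(t)\to\infty$. Otherwise $r(st)/r(t)\to1$ for each $s>0$, so $\bar D$ would contain $\{|z|<1\}\times\{s\}$. Letting $s\to0$ would contradict Proposition \ref{P:disc}.

Consequently every real line parallel to $e$ meets $\Omega$. No such line lies in $\Omega$, as $-e\notin\cC$. At $x\in Z$ we have $\Re(\zeta e,\nu)\le0$ for all $\zeta\in S_\theta$. If $(e,\nu)$ vanished, then $x+S_\theta e$ would lie in $Z$, contrary to strong pseudoconvexity. Hence
\begin{equation}\label{E:phase}
(e,\nu)\ne0,\qquad\bigl|\arg\bigl(-(e,\nu)\bigr)\bigr|\le\frac{\pi-\theta}2 .
\end{equation}
In particular $Z$ is a smooth graph over a real hyperplane, so it is connected and simply connected.

\subsection{Vanishing of the torsion}
Here and in \S\ref{SS:kob} we assume that $\theta<\pi$ and work toward a contradiction.

\begin{Prop}\label{P:torsion}
The torsion $g$ vanishes identically.
\end{Prop}

\begin{proof}
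Let $\chi\ge0$ be a cutoff supported in $B_2$ and equal to one on $B_1$. Write $r=r(t)$ and $\chi_t=\chi\circ A_t$. Since $r\le Ct$, we have $\chi_t=1$ on $B_{cr}$ for a fixed $c>0$.

Let $f$ be bounded and holomorphic near $Z$. Apply Lemma \ref{L:identity} on $b\Omega_t$, with the cutoff $\chi$ and the field $(f\circ A_t^{-1})e$. By Proposition \ref{P:bounds} and the Cauchy--Schwarz inequality, the right side is at most $C\sup_{Z\setminus B_{cr}}|f|$. By \eqref{E:frame} and \eqref{E:scale}, passing back to $Z$ introduces the factor $(rt)^{2/3}/t=(r^2/t)^{1/3}\le Cr^{1/3}$. Thus
\begin{equation}\label{E:key}
\Bigl|\int_Z\chi_tf|g|^2(e,\nu)\,dS\Bigr|\le Cr^{1/3}\sup_{Z\setminus B_{cr}}|f| .
\end{equation}

Suppose that $\cC$ contains a real line, and take $f=1$. By \eqref{E:phase}, the nonnegative function $-|g|^2\ip e\nu$ has integral $O(r^{1/3})$ over $Z\cap B_{cr}$. This function is invariant under translation along the line. Its integral would therefore grow at least linearly in $r$ unless $g\equiv0$.

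Suppose that $\cC$ is pointed. By \eqref{E:weight} and the choice of $w$, there is $A$ such that $|\arg(w+A)|\le3\theta/4$ and $|w+A|\ge c(1+|x|)$ on $\bar\Omega$. Take $f=(w+A)^{-1/2}$. By \eqref{E:phase},
\[
\bigl|\arg\bigl(-f\cdot(e,\nu)\bigr)\bigr|\le\frac{\pi-\theta}2+\frac{3\theta}8<\frac\pi2 .
\]
So the real part of the integrand in \eqref{E:key} has one sign, while the right side is $O(r^{-1/6})$. Letting $t\to\infty$ gives $g\equiv0$.
\end{proof}

Let $\cU=\{v>|z|^2\}$ be the Siegel domain.

\begin{Prop}\label{P:siegel}
There is a biholomorphic map $\Phi:\cU\to\Omega$ with $\det\Phi'=1$.
\end{Prop}

\begin{proof}
Since $k=g=0$, the real fields $L+\bar L$ and $i(L-\bar L)$ generate a Heisenberg Lie algebra which frames $Z$. These two fields are complete. Indeed, by \eqref{E:scale} and Proposition \ref{P:bounds}, $|A_tU|\le C(rt)^{-1/3}$ on $Z\cap A_t^{-1}B_2$. So an integral curve needs time at least $c(rt)^{1/3}$ to pass from $A_t^{-1}B_1$ to the complement of $A_t^{-1}B_2$.

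A finite-dimensional Lie algebra generated by complete vector fields integrates to a group action [Pal]. Thus the Heisenberg group acts on $Z$, transitively and with discrete isotropy. The isotropy is trivial because $Z$ is simply connected. The same description holds for $b\cU$. We obtain a diffeomorphism $\phi:b\cU\to Z$ that matches the fields $L$ on the two hypersurfaces, and so is a CR map.

We now use Lupacciolu's extension theorem [Lup, Theorem 1]. Let $G\subset\C^2$ be a bounded domain, and let $K\subset bG$ be compact and $\mathcal O(\bar G)$-convex, with $bG\setminus K$ a connected $C^1$ hypersurface. Then every continuous CR function on $bG\setminus K$ extends holomorphically to $G$. After normalization, the map \eqref{E:cayley} takes each of $\Omega$ and $\cU$ to such a domain, with $K=\bar G\cap\{s_1s_2=0\}$. Hence $\phi$ and $\phi^{-1}$ have holomorphic extensions $\Phi$ and $\Psi$. These are smooth up to the boundary by Lewy's local extension theorem.

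On $b\cU$, the derivative $\Phi'$ carries the pair $U,\bar LU$ to the corresponding pair for $Z$. So $\det\Phi'=1$ by \eqref{E:frame}, first on $b\cU$ and then on $\cU$. If a CR function $f$ omits a value $c$, then so does its extension, because $1/(f-c)$ also extends. Applying this to supporting linear forms gives $\Phi(\cU)\subset\bar\Omega$. Since $\Phi$ is open, $\Phi(\cU)\subset\Omega$. Likewise $\Psi(\Omega)\subset\cU$. The two maps are mutually inverse by uniqueness of boundary values.
\end{proof}

\subsection{The opening of the cone}\label{SS:kob}
Let $D$ be a limit of the $\Omega_t$ as in \S\ref{SS:rescale}. Affine automorphisms act transitively on $\cU$. So Proposition \ref{P:siegel} gives constant-Jacobian biholomorphic maps $\cU\to\Omega_t$ taking $(0,i)$ to $(0,1)$. After bounded affine changes, all the $\Omega_t$ lie in a product of half-planes. Montel's theorem, applied to these maps and their inverses, yields a biholomorphic map $\cU\to D$ with constant Jacobian.

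Let $\varrho$ be the function on $D$ corresponding to $v-|z|^2$ on $\cU$. Then the Kobayashi metric of $D$ is hermitian, and its determinant is a constant multiple of $\varrho^{-3}$.

Let $S$ be the interior of $S_\theta$. After a shear of $D$ we may assume that
\begin{equation}\label{E:retract}
\{0\}\times S\subset D\subset\C\times S .
\end{equation}
The first inclusion holds because $\bar D$ contains $\{0\}\times S_\theta$ and $D$ contains $(0,1)$. For the second, write the forms in \eqref{E:ell} as $\ell_\eps=w+c_\eps z$, and let $m=\lim r(t)/t$. Since $x_t/t$ accumulates in $\cC$ whenever $x_t\in\Omega$ and $A_tx_t$ converges, the form $w+mc_\eps z$ maps $\bar D$ into $S_{\theta+\eps}$. As $\bar D$ contains $\{|z|\le1\}\times\{1\}$, we have $|mc_\eps|\le1$. Take a limit of these forms as $\eps\to0$ and use it as the new coordinate $w$.

Let $P(w)$ be the reciprocal of the Kobayashi length of $\dee_z$ at $(0,w)$. Thus $P(w)$ is the supremum of the numbers $s>0$ for which some holomorphic map from the unit disc to $D$ has value $(0,w)$ and derivative $(s,0)$ at the origin. Taking convex combinations of such maps shows that \emph{$P$ is concave on $S$}.

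On the other hand, $P$ can be computed. Put $\alpha=\pi/\theta>1$. By \eqref{E:retract}, the map $(z,w)\mapsto(0,w)$ is a holomorphic retraction of $D$. So the Kobayashi metric restricts on $\{0\}\times S$ to the Poincar\'e metric, which is a multiple of $|w|^{\alpha-1}|dw|/\Re w^\alpha$. Along this slice, the derivative of the retraction is a projection of norm one, so $\dee_z$ and $\dee_w$ are orthogonal. The formula for the determinant now gives
\begin{equation}\label{E:P}
P(w)^2=c\,\varrho(0,w)^3\,\frac{|w|^{2\alpha-2}}{(\Re w^\alpha)^2}.
\end{equation}
Being positive and concave, $P$ is nondecreasing on the positive real axis. So $\varrho(0,s)\to\infty$ as $s\to+\infty$.

The fixed point set of a holomorphic self-map of the ball is the intersection of the ball with a complex affine subspace [Rud, Theorem 8.2.3]. Since the Cayley transform is projective, $\{0\}\times S$ corresponds to the intersection of $\cU$ with a complex line. This intersection is unbounded, so the line has the form $z=\text{constant}$. Therefore $\varrho(0,\cdot)$ is the imaginary part of a conformal map from $S$ onto the upper half-plane taking $\infty$ to $\infty$. That is, $\varrho(0,w)$ is a positive multiple of $\Re w^\alpha$. By \eqref{E:P}, up to a positive constant factor,
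\[
P(se^{i\phi})=s^{\mu}\sqrt{\cos\alpha\phi},\qquad\mu=\tfrac32\alpha-1 .
\]
Concavity along the real axis requires $\mu\le1$, so $1<\alpha\le\frac43$. But then
\[
\frac{\dee^2P}{\dee v^2}(1)=\mu-\frac{\alpha^2}2=\frac{(\alpha-1)(2-\alpha)}2>0,
\]
which contradicts concavity. We conclude that $\theta=\pi$.

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{T:main}]
The quadrics are stationary by Example \ref{X:rigid}. Conversely, let $\Omega\in\cS$. We have shown that $\theta=\pi$ and that $Z$ is an entire graph in the direction $e$. After multiplying $w$ by $i$, this says that $\Omega=\{v>F(z)\}$ for a smooth convex function $F$ on $\C$.

By Example \ref{X:rigid}, $F_{z\bar z}^{-2/3}$ is a positive harmonic function on $\C$, so it is constant. The second derivatives of $F$ are then harmonic, and by convexity they are bounded. Hence $F$ is a quadratic polynomial. A complex affine change of coordinates reduces it to $|z|^2+\beta\Re z^2$ with $\beta\ge0$, and convexity gives $\beta\le1$.
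\end{proof}

\begin{proof}[Proof of Corollary \ref{C:main}]
By the theorem, the region above the graph is $\{Q<0\}$ for a convex quadratic polynomial $Q$. This region meets each line in the $v$-direction in a ray. So the quadratic part of $Q$, being positive semidefinite, does not involve $v$, and the coefficient of $v$ is nonzero. Now solve $Q=0$ for $v$.
\end{proof}

The hypersurface in Example \ref{X:cat} is not a graph. The following question is not settled by the results above.

\begin{Q}
Must the torsion vanish on every stationary graph over $\C\times\R$, convex or not?
\end{Q}

\begin{thebibliography}{Ham}

\bibitem[BH]{BH} D. E. Barrett and C. Hammond, \emph{Remarks on variational problems for Fefferman's measure}, arXiv:1109.5882.

\bibitem[Cal]{Cal} E. Calabi, \emph{Hypersurfaces with maximal affinely invariant area}, Amer. J. Math. \textbf{104} (1982), 91--126.

\bibitem[CY]{CY} J. S. Case and P. Yang, \emph{A Paneitz-type operator for CR pluriharmonic functions}, Bull. Inst. Math. Acad. Sin. (N.S.) \textbf{8} (2013), 285--322.

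\bibitem[Che]{Che} S.-S. Chern, \emph{Affine minimal hypersurfaces}, in Minimal submanifolds and geodesics, North-Holland, 1979, 17--30.

\bibitem[CE]{CE} S. N. Curry and P. Ebenfelt, \emph{Bounded strictly pseudoconvex domains in $\C^2$ with obstruction flat boundary II}, Adv. Math. \textbf{352} (2019), 611--631.

\bibitem[DL]{DL} S. Donaldson and F. Lehmann, \emph{Volume functionals on pseudoconvex hypersurfaces}, arXiv:2305.09932.

\bibitem[Fef]{Fef} C. Fefferman, \emph{Parabolic invariant theory in complex analysis}, Adv. Math. \textbf{31} (1979), 131--262.

\bibitem[Fra]{Fra} S. Frankel, \emph{Complex geometry of convex domains that cover varieties}, Acta Math. \textbf{163} (1989), 109--149.

\bibitem[Ham]{Ham} C. Hammond, \emph{Variational problems for Fefferman hypersurface measure and volume-preserving CR invariants}, J. Geom. Anal. \textbf{21} (2011), 372--408.

\bibitem[Li]{Li} S.-Y. Li, \emph{Characterization for a class of pseudoconvex domains whose boundaries having positive constant pseudo scalar curvature}, Comm. Anal. Geom. \textbf{17} (2009), 17--39.

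\bibitem[Lup]{Lup} G. Lupacciolu, \emph{A theorem on holomorphic extension of CR-functions}, Pacific J. Math. \textbf{124} (1986), 177--191.

\bibitem[OA1]{OA1} OpenAI, \emph{The affine Bernstein theorem in dimensions three through nine}, preprint, 2026, github.com/openai/math.

\bibitem[OA2]{OA2} OpenAI, \emph{A smooth nonquadratic entire affine maximal graph in dimension ten}, preprint, 2026, github.com/openai/math.

\bibitem[Pal]{Pal} R. S. Palais, \emph{A global formulation of the Lie theory of transformation groups}, Mem. Amer. Math. Soc. \textbf{22} (1957).

\bibitem[Rud]{Rud} W. Rudin, \emph{Function theory in the unit ball of $\C^n$}, Springer, 1980.

\bibitem[TW]{TW} N. S. Trudinger and X.-J. Wang, \emph{The Bernstein problem for affine maximal hypersurfaces}, Invent. Math. \textbf{140} (2000), 399--422.

\bibitem[Zim]{Zim} A. M. Zimmer, \emph{Gromov hyperbolicity and the Kobayashi metric on convex domains of finite type}, Math. Ann. \textbf{365} (2016), 1425--1498.

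\end{thebibliography}

\end{document}
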